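\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\Sph}{|\mathbb S^{d-1}|}

\title{Collapsing shells in the parabolic-parabolic Keller--Segel model\\ in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every dimension $d\ge3$ and for every relaxation time $\tau>0$, we find an open set of smooth radial data for which the parabolic-parabolic Keller--Segel system forms a Dirac mass in finite time. The total mass can be prescribed. The cells gather on a thin sphere whose radius is asymptotic to $\sqrt{4k_d(T-t)/\tau}$, with an explicit constant $k_d$, and their maximal density grows like $(T-t)^{-(d-1)}$. Neither exponent is that of the parabolic-elliptic model. The proof uses cumulated densities, in which the motion of the sphere is governed by a Stefan problem.

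\smallskip
\noindent{\bf Keywords:} Keller--Segel model, chemotactic collapse, type II blowup, self-similar solution, Stefan problem.

\noindent{\bf MSC:} 35B44, 35K40, 35R35, 92C17.
\end{abstract}

\section{Introduction}

The Keller--Segel system describes cells which secrete a chemical and climb its gradient. One of the oldest questions about it is that of \emph{chemotactic collapse}: can a positive mass of cells gather at one point in finite time, and if so, how? We study this question for
\begin{equation}\label{KS}
n_t=\Delta n-\nabla\cdot(n\nabla c)\,,\qquad \tau\,c_t=\Delta c+n\,,\qquad x\in\R^d,
\end{equation}
where $n$ is the density of the cells, $c$ is the concentration of the chemical and $\tau>0$. In the plane, collapsing solutions of the parabolic-parabolic model were constructed by Herrero and Vel\'azquez \cite{HV} and by Schweyer \cite{Sch}. Here we assume that $d\ge3$.

For $\tau=0$, two stable radial mechanisms of blowup are known \cite{BCKSV}. The first is self-similar and concentrates no mass; see \cite{GS,CS}. In the second, the cells form a thin shell which implodes and produces a Dirac mass. It was found by Herrero, Medina and Vel\'azquez \cite{HMV}, and its existence and stability were proved by Collot, Ghoul, Masmoudi and Nguyen \cite{CGMN}. The radius of that shell is of order $(T-t)^{1/d}$, and its density is of order $(T-t)^{-2(d-1)/d}$.

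For $\tau>0$ the system no longer reduces to a scalar equation, and much less is known. For the model with a degradation term, Winkler proved that radial solutions of low free energy blow up, in a ball \cite{W13} and in $\R^d$ \cite{W20b}. He also obtained pointwise upper bounds near the singularity \cite{W20a}. A recent blowup criterion can be found in \cite{LZ}. These results identify neither a rate nor a profile. We know of no published solution of the parabolic-parabolic model in dimension $d\ge3$ which has been shown to form a Dirac mass at its blowup time. The shell of \cite{CGMN} cannot simply be perturbed: it moves faster than the chemical can diffuse, however small $\tau$ is.

Our starting point is the work of Biler, Corrias and Dolbeault \cite{BCD} on forward self-similar solutions in the plane; see also \cite{B98}. They describe a solution by the cumulated density $\phi$ of the cells and the flux $S$ of the chemical. These two functions coincide if $\tau=0$. For $\tau>0$, $S$ lags behind $\phi$, and the lag allows a large mass to move at the diffusive scale. We use the same mechanism backward in time. When $d\ge3$, any fixed mass becomes large at small scales. The lag then cancels, to leading order, the inward pull of the shell on itself.

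Let $k_d$ be the unique positive root of $h(k)=1/2$, where
\[
h(k):=\int_0^k\Big(1-\frac yk\Big)^{\frac{d-2}2}\e^{-y}\dd y
\]
increases from $0$ to $1$. Numerically, $k_3\approx1.13$ and $k_4\approx1.59$.

\begin{theorem}\label{T1}
Let $d\ge3$, $\tau>0$, $M>0$ and $\delta\in(0,1)$. There is an open set of smooth nonnegative radial initial data, containing data of mass $M$, for which the solution of \eqref{KS} blows up at a finite time $T$ in the following way. There are a constant $M_*\ge(1-\delta)\|n_0\|_{L^1}$ and a function $R$ such that, as $t\to T$,
\[
R(t)^2\sim\frac{4k_d}\tau\,(T-t)\,,\qquad
n(x,t)=\frac{\sigma(t)^2}8\left[\cosh^{-2}\Big(\frac{\sigma(t)\,(|x|-R(t))}4\Big)+o(1)\right]
\]
uniformly in $x\in\R^d$, where $\sigma(t)=M_*/(\Sph\,R(t)^{d-1})$. In particular,
\[
\|n(t)\|_{L^\infty}\sim\frac{M_*^2}{8\,\Sph^2}\Big(\frac{\tau}{4k_d\,(T-t)}\Big)^{d-1},
\]
and $n(t)$ converges weakly to a measure with an atom of mass at least $M_*$ at the origin.
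\end{theorem}

The topology is specified in Section~\ref{S3}. The cross-section of the shell is the same as in \cite{HMV,CGMN}, but its law of motion is different. Apart from the variables of \cite{BCD}, the proof uses two classical tools: the free energy of the system, which we localize with a backward Gaussian in the manner of \cite{GK,St}, and rescaling combined with Liouville theorems.

Section~\ref{S2} solves the free boundary problem which determines $k_d$. Section~\ref{S3} contains the detailed statements. The \emph{a priori} estimates are established in Section~\ref{S4} and the theorems are proved in Section~\ref{S5}. Section~\ref{S6} gathers some concluding remarks.

\section{Cumulated densities and self-similar shells}\label{S2}

For a radial solution of mass $\mu\,\Sph$, we set
\[
\phi(r,t):=\frac1\mu\int_0^r n(s,t)\,s^{d-1}\dd s\in[0,1]\,,\qquad S:=-\frac1\mu\,r^{d-1}c_r\,,\qquad W:=\phi-S\,.
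\]
The function $W$ measures the lag. With $Lf:=f_{rr}-\frac{d-1}rf_r$, system \eqref{KS} becomes
\begin{equation}\label{sys}
\phi_t=L\phi+\mu\,r^{1-d}\,S\,\phi_r\,,\qquad \tau\,S_t=-LW=LS-L\phi\,.
\end{equation}
The dilation $(r,t)\mapsto(\varrho\,r,\varrho^2t)$ only changes $\mu$ into $\mu\varrho^{2-d}$.

The following heuristic explains the limit problem. For large $\mu$, the first equation is a Burgers equation with small viscosity. A shock at $r=R$, joining $0$ to $m$, has speed $\mu R^{1-d}(W-m/2)$. It can move at the diffusive scale only if $W=m/2$ there. With $H$ the Heaviside function, we are led to
\begin{equation}\label{stefan}
S=m\,H(r-R(t))-W\,,\qquad \tau\,S_t=-LW\ \text{ in distributions}\,,\qquad W(R(t),t)=\frac m2\,.
\end{equation}
This is a Stefan problem of supercooled type. To describe its self-similar solution, let
\[
G(y):=\int_0^ys^{d-1}\e^{s^2}\dd s\,,\qquad V_k(\rho):=\frac12\min\Big\{1,\frac{G(\sqrt k\,\rho)}{G(\sqrt k)}\Big\}\,,\qquad V:=V_{k_d}\,,\qquad b:=\frac{4k_d}\tau\,.
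\]
Two integrations by parts give
\begin{equation}\label{A}
A(k):=4k\int_0^1\Big(\frac12+V_k(\rho)\Big)\rho\dd\rho=\frac d2+2k-\frac k{h(k)}\,.
\end{equation}
Hence $A(k)-d/2$ has the sign of $k-k_d$.

\begin{proposition}\label{P1}
Let $m>0$, and let $I=(-\infty,0)$ or $I=[t_-,0)$. Let $R>0$ and $W$ be continuous on $I$ and on $(0,\infty)\times I$ respectively. Suppose that they satisfy \eqref{stefan} and $0\le W\le C\min\{1,(r/R)^d\}$. Assume that $R(t)\to\infty$ as $t\to-\infty$ in the first case, and that $W(r,t_-)=m\,V(r/R(t_-))$ in the second. Then, for some $T_0\ge0$,
\[
R(t)^2=b\,(T_0-t)\,,\qquad W(r,t)=m\,V(r/R(t))\,.
\]
\end{proposition}

\begin{proof}
By homogeneity we take $m=1$. Away from the curve $r=R(t)$ we have $\tau W_t=LW$, and $\eps r$ is a supersolution of this equation for any $\eps>0$. In $\{r\ge R(t)\}$, the bounded function $|W-1/2|$ vanishes on the curve. It lies below $\eps r$ at $t=t_-$, or for all sufficiently negative $t$. By the maximum principle, $W=1/2$ in this region.

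Now test the equation for $S$ with $r\chi(r)$, where $\chi$ is a cutoff equal to $1$ on a large interval $[0,N]$. We obtain, for some $T_0\ge0$,
\begin{equation}\label{virial}
\int_0^{R(t)}\Big(\frac12+W\Big)r\dd r=\frac d{2\tau}\,(T_0-t)\,.
\end{equation}
(This is the analogue of the identity $M/2\pi=\frac\tau4\int S$ in \cite{BCD}.) Thus $k(t):=\tau R(t)^2/(4(T_0-t))$ has a finite supremum $k^+$ and a positive infimum $k^-$. In the second case, $k(t_-)=k_d$ by \eqref{A}.

With $y^2=\tau r^2/(4(T_0-t))$, the function $G(y)$ solves $\tau W_t=LW$. On the curve we have $G(\sqrt{k^-})\le G(y)\le G(\sqrt{k^+})$. For $r\le R(t)$, both $W$ and $G(y)$ are $O(r/R(t))$. The same comparison as above therefore gives
\[
\frac{G(y)}{2\,G(\sqrt{k^+})}\le W\le\frac12\min\Big\{1,\frac{G(y)}{G(\sqrt{k^-})}\Big\}\qquad\text{for }r\le R(t)\,.
\]
Insert these bounds into \eqref{virial}, along times at which $k(t)\to k^+$ and $k(t)\to k^-$ respectively. We find $A(k^+)\le d/2\le A(k^-)$, that is, $k^+\le k_d\le k^-$. So $k^+=k^-=k_d$, and the two bounds on $W$ coincide.
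\end{proof}

\section{Main results}\label{S3}

The stationary shock of height $m$ is
\[
\Phi_m(x):=\frac m{1+\e^{-mx/2}}\,,\qquad \Phi_m'=\frac12\,\Phi_m\,(m-\Phi_m)=\frac{m^2}8\cosh^{-2}\Big(\frac{mx}4\Big)\,,\qquad\Phi:=\Phi_1\,.
\]
We consider smooth radial data with $n_0\ge0$ and with $r^{d-1}c_0'$ uniformly continuous. We call them \emph{admissible} if
\begin{gather*}
\sup_{|r-1|\le1/8}\big|\phi_0'-\mu\,\Phi'(\mu(r-1))\big|<\e^{-\mu/32},\qquad
\sup_{|r-1|\ge1/8}(1+r)^{d+1}\big(n_0+|\nabla n_0|\big)<\e^{-\mu/32},\\
\sup_{r>0}\,|W_0/V-1|<\mu^{-1/2}.
\end{gather*}
Admissible data exist for all large $\mu$. Indeed, cut off $\mu\Phi'(\mu(r-1))$ outside $|r-1|\le1/10$, normalize its integral, and smooth the corner of $V$. The corresponding $c_0$ is bounded, and can be made positive by adding a constant. Admissibility is an open condition for the norms of $(1+r)^{d+1}(n_0,\nabla n_0)$ and of $\max\{r^{-1},r^{d-1}\}\,c_0'$ in $L^\infty$. This is the topology of Theorem~\ref{T1}.

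By standard theory, such data have a unique classical solution on a maximal interval $[0,T)$. It can be continued as long as $n$ and $\nabla c$ stay bounded, and $n>0$ for $t>0$. On compact time intervals $c_r$ is bounded. Linear estimates for \eqref{sys} then show that $W/\min\{1,r^d\}$ is continuous in time, uniformly in $r$.

We define the radius $R(t)$ of the shell, its inverse thickness $\lambda(t)$, and the effective coupling $\Lambda(t)$ by
\[
\phi(R(t),t)=\tfrac12\,,\qquad\lambda:=\mu R^{1-d},\qquad\Lambda:=\mu R^{2-d}.
\]
We say that the solution is \emph{trapped} on $[0,t_*]$ if, for $0\le t'\le t\le t_*$,
\begin{gather}
\big|W(r,t)/V(r/R(t))-1\big|\le\tfrac1{100}\quad\text{for all }r>0\,,\label{B1}\\
\phi\le W/2\ \text{ for }r\le R-4/\lambda\,,\qquad\phi\ge3/4\ \text{ for }r\ge R+4/\lambda\,,\label{B2}\\
\big|R(t')^2-R(t)^2-b\,(t-t')\big|\le\tfrac1{100}\,R(t')^2.\label{B3}
\end{gather}
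For large $\mu$, admissible data satisfy these conditions at $t=0$.

\begin{theorem}\label{T2}
There is $\mu_0(d,\tau)$ such that, if $\mu\ge\mu_0$, every solution with admissible data is trapped on $[0,T)$. Moreover $T<\infty$ and $R(t)\to0$ as $t\to T$.
\end{theorem}

\begin{theorem}\label{T3}
For such a solution, $m:=\lim_{t\to T}\phi(2R(t),t)$ exists and $m\ge1-C\e^{-\kappa\mu}$, where $C,\kappa>0$ depend only on $d$ and $\tau$. Let $\Phi_m(x_m)=1/2$. As $t\to T$, we have $R(t)^2\sim b\,(T-t)$,
\[
W(\rho R(t),t)\to m\,V(\rho)\quad\text{locally uniformly in }\rho\ge0\,,
\]
and
\[
\sup_{r\ge0}\big|\lambda^{-2}\,n(r,t)-\Phi_m'\big(\lambda(r-R)+x_m\big)\big|\to0\,.
\]
\end{theorem}

In particular, the field just outside the shell is asymptotically \emph{half} of the Newtonian field of its mass.

\section{Qualitative properties of $\phi$ and $W$}\label{S4}

In this section $\mu$ is large, the data are admissible, and only times at which the solution is trapped are considered. By \eqref{B3}, $\Lambda\ge\mu/C$ at such times. The constants $C$, $a$, $\kappa>0$ depend only on $d$ and $\tau$ unless otherwise indicated, and may change from line to line. Parabolic cylinders are backward in time and truncated at $t=0$. The linear estimates we use can be found in \cite{LSU}. We write $\nu:=\phi_r$.

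To \emph{normalize at $t_0$} means to apply the dilation with $\varrho=R(t_0)$. Then $R(t_0)=1$, and $\mu$ is replaced by $\Lambda=\Lambda(t_0)$. In these variables we set $J:=[t_0-\theta,t_0]\cap[0,\infty)$, with $\theta:=1/(100\,b)$. By \eqref{B3}, $|R-1|\le1/50$ on $J$.

\subsection{Preliminary estimates}

Conditions \eqref{B1}--\eqref{B2} give $|S|\le1$ and
\begin{equation}\label{sign}
-C\Big(\frac rR\Big)^d\le S\le-a\Big(\frac rR\Big)^d\ \text{ for }r\le R-\frac4\lambda\,,\qquad S\ge\frac15\ \text{ for }r\ge R+\frac4\lambda\,.
\end{equation}
So the cells are pushed towards the shell from both sides.

Normalize at $t_0$, and suppose that $\ell=|R(t)-R(t')|\ge C/\Lambda$ for some $t,t'\in J$. On the middle third of the interval between the two radii, $S(t)$ and $S(t')$ have opposite signs and modulus at least $a$. Testing $\tau S_t=-LW$ with a bump function supported there gives $a\ell\le C|t-t'|/\ell$. Hence
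\begin{equation}\label{path}
|R(t)-R(t')|\le C\big(|t-t'|^{1/2}+1/\Lambda\big)\qquad\text{for }t,t'\in J\,.
\end{equation}

Since $|S|\le1$, the first equation in \eqref{sys} has bounded coefficients at the scale $1/\lambda_r$, where $\lambda_r:=\max\{\mu r^{1-d},4/r\}$. If $Q$ is the cylinder of radius $1/\lambda_r$ at $(r,t)$, the gradient estimate reads
\begin{equation}\label{grad}
\nu(r,t)\le C\lambda_r\operatorname*{osc}_Q\phi+C\sup_{Q\cap\{t=0\}}\nu\,,
\end{equation}
where the last term is absent if $Q$ does not meet $\{t=0\}$.

\begin{lemma}\label{L1}
Normalize at $t_0$. Then:
\begin{itemize}
\item[(i)] $\phi(r,t_0)\le C\e^{-\kappa\Lambda}r^d$ for $r\le4/5$.
\item[(ii)] $\phi(1-y/\Lambda,t_0)\le C\e^{-\kappa y}$ for $0\le y\le\Lambda/2$.
\item[(iii)] Let $N\ge3$, and let $\Lambda$ be large in terms of $N$. If $t_1\in J$ and $t_0-t_1\ge\Lambda^{-1/2}$, then
\[
\phi(1+y/\Lambda,t_0)\ge\phi(N,t_1)-C_N\,\e^{-\kappa_Ny}\qquad\text{for }0\le y\le\Lambda\,.
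\]
If $0\in J$, the same inequality holds with $1$ in place of $\phi(N,t_1)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\Delta_{d+2}$ be the radial Laplacian of $\R^{d+2}$. The functions $w=\phi/r^d$ and $z=S/r^d$ solve
\begin{equation}\label{wz}
w_t=\Delta_{d+2}w+\Lambda z\,(d\,w+rw_r)\,,\qquad \tau z_t=\Delta_{d+2}z-\Delta_{d+2}w\,.
\end{equation}
Here $d\,w+rw_r=r^{1-d}\nu\ge0$. For $r\le r_1:=0.85$ and $t\in J$ we have $w\le C$ and $z\le-a$. So $w$ is a subsolution of the first equation with $z$ replaced by $-a$. For small $\kappa$, comparison gives
\[
w\le C\e^{\kappa\Lambda(r^2-r_1^2)}+\e^{-ad\Lambda(t-t_1)}\sup_{r\le r_1}w(r,t_1)\,,\qquad t_1=\min J\,.
\]
Either $t_0-t_1=\theta$, or $t_1=0$ and the supremum is $O(\e^{-\mu/32})$. This proves (i).

For the other two statements we use the identity
\[
\frac{\rm d}{{\rm d}t}\int\zeta\,\nu\dd r=\int\Big[\zeta_t+\zeta_{rr}+\Big(\frac{d-1}r-\Lambda r^{1-d}S\Big)\zeta_r\Big]\nu\dd r\,.
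\]

(ii) Take $\zeta=\min\{1,\e^{\kappa\Lambda(\xi(t)-r)}\}$ with $\xi(t)=\max\{\frac12,1-y/\Lambda-\beta\Lambda(t_0-t)\}$. The corner of $\zeta$ is concave and contributes a negative term. If $\kappa$ and $\beta$ are small, then by \eqref{sign} the bracket is nonpositive for $r\le R-4/\lambda$. For larger $r$ it is at most $C\Lambda^2\e^{-\kappa\Lambda(R-\xi)}$. By \eqref{path} and Young's inequality,
\[
\Lambda\,(R(t)-\xi(t))\ge\min\big\{y+\tfrac12\beta\Lambda^2(t_0-t)-C,\ \Lambda/4\big\}\,.
\]
So $\int\zeta\nu$ increases by at most $C\e^{-\kappa y}+C\e^{-\kappa\Lambda/8}$ on $J$. At $t=t_0-\theta$ it is exponentially small in $\Lambda$, by (i). If $0\in J$, admissibility bounds it at $t=0$ by $C\e^{-\kappa y}+C\e^{-\mu/32}$. At $t=t_0$ it is at least $\phi(1-y/\Lambda,t_0)$. After decreasing $\kappa$, (ii) follows.

(iii) Take $\zeta=\min\{1,\e^{\kappa\Lambda(r-\xi(t))}\}$ with $\xi(t)=\min\{N+1,1+y/\Lambda+\beta\Lambda(t_0-t)\}$, where $\kappa$ and $\beta$ are small in terms of $N$. Now the bracket is nonpositive for $r\ge R+4/\lambda$. For smaller $r$ it is at most $C\Lambda^2(1+1/r)\,\e^{-\kappa\Lambda(\xi-R)}$, and $\int\nu/r\dd r\le C$. We conclude as in (ii). Indeed $\int\zeta\nu\ge1-\phi(1+y/\Lambda,t_0)$ at $t_0$, while $\int\zeta\nu\le1-\phi(N,t_1)+\e^{-\kappa\Lambda}$ at $t_1$, because $\xi(t_1)=N+1$. At $t=0$ we use admissibility instead.
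\end{proof}

Let $m(t):=\phi(2R(t),t)$. Taking $N=3$ and $y=\Lambda$ in (iii), we get $m(t_0)\ge m(t_1)-C\e^{-\kappa\Lambda(t_0)}$. Divide a time interval into steps of length comparable to $R^2$. By \eqref{B3}, $R$ decreases geometrically along these steps, so that $\Lambda$ increases geometrically. \emph{This is where we need $d\ge3$.} The errors can be summed, and we obtain
\begin{equation}\label{mass}
m(t)\ge1-C\e^{-\kappa\mu},\qquad m(t)\ge m(t')-C\e^{-\kappa\Lambda(t')}\quad\text{if }t-t'\ge\tfrac12\theta R(t')^2.
\end{equation}

From now on we pass to the limit in one of two regimes, and $o(1)$ refers to either of them.
\begin{itemize}
\item[(A)] A sequence of admissible data with $\mu\to\infty$, and arbitrary times up to which the solutions are trapped. We set $m=1$.
\item[(B)] One solution, trapped on $[0,T)$ with $R(t)\to0$, and times $t\to T$. By \eqref{B3}, $T-t'\ge\frac{99}{100}R(t')^2/b$. So \eqref{mass} shows that $m(t)$ has a limit, which we call $m$.
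\end{itemize}
In both regimes $\Lambda\to\infty$. In regime (B), Lemma~\ref{L1}(iii) also gives $\limsup\phi(NR(t),t)\le m$ for every $N$. Together with \eqref{path} and \eqref{grad}, this yields
\begin{equation}\label{tails}
|\phi-m\,H(r-R)|+\frac\nu\lambda\le C\e^{-\kappa\lambda|r-R|}+o(1)\qquad\text{for }\frac R2\le r\le NR\,,
\end{equation}
for each fixed $N$. In regime (A), the bound on $\phi$ holds for all $r$.

\subsection{Estimates away from the shell}

The operator which maps $\phi$ to $S$ is not bounded on $L^\infty$. We get around this by using the fact that cells outside the shell move fast.

\begin{lemma}\label{L2}
Let $Q$ be a cylinder of radius $2\ell\le r_0/2$ at $(r_0,t_0)$, and let $\lambda_*=\max\{\mu r_0^{1-d},1/\ell\}$. Assume that $|S|\ge a_1>0$ and $\operatorname{osc}\phi\le\delta$ on $Q$, and that $\nu\le\delta\lambda_*$ on $Q\cap\{t=0\}$. Then, in the cylinder of radius $\ell$, $W$ differs by at most $C(a_1)\,\delta$ from a solution of $\tau W_t=LW$.

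Moreover, after normalization at $t_0$, $W/r^d$ differs by $O(\e^{-\kappa\Lambda})$ from a solution of $\tau y_t=\Delta_{d+2}y$ in $\{r\le3/5\}\times J$.
\end{lemma}

\begin{proof}
Consider cylinders $Q_\rho$ of radius $\rho\le\ell/8$ whose vertex lies in the cylinder of radius $3\ell/2$. The gradient estimate gives $\nu\le C\lambda_*\delta$ there. If $\rho\ge1/\lambda_*$, test the equation for $\phi$, minus a constant, with a cutoff at scale $\rho$. As $S$ has one sign, this gives $a_1\lambda_*\iint_{Q_\rho}\nu\le C\delta\rho$. In all cases,
\begin{equation}\label{occ}
\rho^{-2}\iint_{Q_\rho}\nu\le C\delta\min\{\lambda_*\rho,(\lambda_*\rho)^{-1}\}\,.
\end{equation}
Let $\chi$ be a cutoff, equal to $1$ in the cylinder of radius $\ell$ and supported in that of radius $3\ell/2$. Let $Z$ solve $\tau Z_t-LZ=-r^{d-1}(\chi r^{1-d}\nu)_r$ with zero initial data, after a smooth extension of the coefficients to the line. The derivative of the fundamental solution at time lag $s$ and distance $x$ is bounded by $Cs^{-1}\e^{-\kappa x^2/s}$. So the lags $s\approx\rho^2$ contribute to $|Z|$ at most a constant times the right hand side of \eqref{occ}. Summing over dyadic $\rho$, we get $|Z|\le C\delta$. Where $\chi=1$, the function $S-Z$ solves the homogeneous equation. Since $W=\phi-S$, the first statement follows.

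For the second one we use \eqref{wz}. By Lemma~\ref{L1}(i), \eqref{sign} and the gradient estimate at scale $1/\Lambda$, both $w$ and $w_r$ are $O(\e^{-\kappa\Lambda})$ for $r\le7/10$. The source term in the equation for $z$ is therefore the divergence of an exponentially small field.
\end{proof}

\subsection{A local energy estimate}

Normalize at $t_0$ and let
\[
v:=-\frac{\phi_t}\nu\,,\qquad g:=\log\frac{r^{1-d}\nu}\Lambda\,,\qquad p:=\Big(W-\frac m2\Big)^2,\qquad q:=\phi\,(m-\phi)\,.
\]
The first equation in \eqref{sys} is the balance of forces
\begin{equation}\label{force}
\Lambda r^{1-d}S=-v-g_r\,.
\end{equation}
The second one gives $\frac12(p+q)_t=\tau^{-1}(W-\frac m2)LW-S\phi_t$. Hence the energy density $e:=\frac12r^{1-d}(p+q)+\Lambda^{-1}\nu(g-1)$ satisfies
\begin{equation}\label{energy}
e_t=\frac1{2\tau}\big(r^{1-d}p_r\big)_r-\frac1\Lambda(\nu vg)_r-\frac1\tau\,r^{1-d}W_r^2-\frac1\Lambda\,\nu v^2.
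\end{equation}

\begin{lemma}\label{L3}
There are $\gamma,\ell_0>0$ such that, after normalization at $t_0$,
\[
\frac1\ell\int_{|r-1|\le\ell}p(r,t_0)\dd r\le C\Big(\ell^{2\gamma}+\frac1{\Lambda\ell}\Big)+o(1)\qquad\text{uniformly for }\frac1\Lambda\le\ell\le\ell_0\,.
\]
\end{lemma}

\begin{proof}
Let $\eps=o(1)$ bound the last term of \eqref{tails} on $J$, with $N=2$. Put
\[
s:=t_0-t+\ell^2,\qquad \zeta:=\chi(r)^2\,s^{-1/2}\e^{-\tau(r-1)^2/(4s)},\qquad\Theta:=\sqrt\eps+\frac1{\Lambda\sqrt s}+\sqrt s\,.
\]
Here $\chi$ is supported in $[\frac34,\frac32]$ and equals $1$ for $|r-1|\le\frac18$. We restrict ourselves to $s\le s_1$, where $s_1$ is a small constant. Let
\[
E:=\int e\,\zeta\dd r\,,\qquad D:=\int\big(W_r^2+\Lambda^{-1}\nu v^2\big)\,\zeta\dd r\,.
\]
On the support of $\chi$ we have $\nu\le C\Lambda$, and \eqref{tails} gives
\[
|q|+\Lambda^{-1}\nu\,(1+g^2)\le C\big(\sqrt\eps+\e^{-\kappa\Lambda|r-R|}\big)\,.
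\]
Thus $E=\frac12\int r^{1-d}p\,\zeta\dd r+O(\Theta)$.

Multiply \eqref{energy} by $\zeta$ and integrate. The Gaussian solves $\tau\zeta_t+\zeta_{rr}=0$ and $p$ is bounded, so the terms containing $p$ are $O(s^{-1/2})$. The other terms containing $\zeta_t$ are $O(\Theta/s)$. The flux term is bounded by
\[
\frac1{2\Lambda}\int\nu v^2\zeta\dd r+\frac1{2\Lambda}\int\nu g^2\,\frac{\zeta_r^2}\zeta\dd r\,,
\]
and the second term here is $O(\Theta/s)$ as well. Therefore
\begin{equation}\label{Et}
E_t\le-aD+C\,\Theta/s\,.
\end{equation}

Next we show that $W$ is close to $m/2$ somewhere near the shell. Let $\chi_s$ be a cutoff at scale $\sqrt s\ge1/\Lambda$ around $R(t)$, wide enough that $\int\chi_s\nu\ge1/4$; this is possible by \eqref{B2}. By \eqref{path}, its support lies in $|r-1|\le C\sqrt s$, where $\zeta\ge a\,s^{-1/2}$ if $s_1$ is small. From \eqref{force},
\[
\int S\chi_s\nu\dd r=\frac1\Lambda\int\Big[r^{1-d}\big(r^{2d-2}\chi_s\big)_r-r^{d-1}\chi_sv\Big]\nu\dd r=O\big(\Theta+\sqrt{sD}\,\big)\,.
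\]
Also $\int(\phi-\frac m2)\chi_s\nu\dd r=\frac12\int q\,\chi_s'\dd r=O(\Theta)$. Subtracting, we find a point with $|r-1|\le C\sqrt s$ at which $p\le C(sD+\Theta)$. The Poincar\'e inequality for the Gaussian weight on $|r-1|\le1/8$ now gives $\int p\,\zeta\le C(sD+\Theta)$. Hence $E\le C(sD+\Theta)$.

Combining this with \eqref{Et}, we get $E_t\le(-\gamma E+C\Theta)/s$ for some $\gamma\in(0,1/2)$. In other words, $(s^{-\gamma}E)_t\le Cs^{-\gamma-1}\Theta$. We integrate this up to $t_0$. We start either from $s=s_1$, where $E\le C$, or from $t=0$, where $E\le C\Theta$ by admissibility. This yields $E(t_0)\le C(\ell^{2\gamma}+\sqrt\eps+1/(\Lambda\ell))$.
\end{proof}

\subsection{The structure of the shell}

\begin{lemma}\label{L4}
In both regimes, locally uniformly in $x=\lambda(r-R)$,
\[
W\to m/2\,,\qquad\phi\to\Phi_m(x+x_m)\,.
\]
In regime (B) the convergence of $\phi$ holds in $C^1_{\rm loc}$. Moreover,
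\begin{equation}\label{near}
\lim_{\delta\to0}\ \limsup\ \sup_{|r-R|\le\delta R}|W-m/2|=0\,.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the limit system.} Along a sequence of times $t_0$, we use the variables $\lambda(t_0)(r-R(t_0))$ and $\lambda(t_0)^2(t-t_0)$, and call them $x$ and $t$. The functions $S$, $\phi$ and $\phi_x$ are bounded. By parabolic estimates, a subsequence converges locally uniformly to a solution of
\[
\phi_t=\phi_{xx}+S\phi_x\,,\qquad\tau S_t=S_{xx}-\phi_{xx}\,,\qquad x\in\R\,.
\]
The convergence holds up to the initial time, and $\nu=\phi_x$ also converges away from that time.

Suppose first that the limit is defined on a bounded time interval. This only happens in regime (A), and the initial datum is then a translate of the stationary solution $(\Phi,\Phi-\frac12)$. Duhamel's formula and Gronwall's lemma, applied to $(\phi_x,S)$ in $L^\infty$, show that the limit is this stationary solution.

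So we may assume that the limit is defined for all $t\le0$. Then $\nu>0$ by the strong maximum principle. Let $\phi(X(t),t)=1/2$. By \eqref{path}, \eqref{tails} and Lemma~\ref{L3}, we have $0\le\phi\le m$ and
\begin{equation}\label{limit}
|X(t)|\le C(1+|t|^{1/2})\,,\qquad q+\nu\le C\e^{-\kappa|x-X(t)|},\qquad\int_\R p\dd x\le C\,.
\end{equation}

\emph{Step 2: the energy is at least $E_*$.} The identities \eqref{force} and \eqref{energy} hold with $d=\Lambda=1$. Let $E(t)=\int e\dd x$ and $D(t)=\int(W_x^2+\nu v^2)\dd x$. The quantity
\[
E_*:=\int\nu\log\frac q2\dd x=\int_0^m\log\frac{\phi\,(m-\phi)}2\dd\phi
\]
is a constant, and
\[
E(t)-E_*=\int\Big[\frac p2+\nu\log\frac\nu{q/2}-\nu+\frac q2\Big]\dd x\ge0\,.
\]
Equality holds only if $W=m/2$ and $\nu=q/2$. It is therefore enough to prove that $E(t)\le E_*$.

\emph{Step 3: the energy is at most $E_*$.} Let $\zeta=\chi(x/K)^2$, where $\chi=1$ on $[-1,1]$ and $\chi=0$ outside $[-2,2]$. For small $a$ and large $K$, we have $|X|\le K/2$ on $[-aK^2,0]$. On this interval, \eqref{energy} and \eqref{limit} give
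\begin{equation}\label{loc}
\frac{\rm d}{{\rm d}t}\int e\,\zeta+\int\Big(\frac{W_x^2}\tau+\frac{\nu v^2}2\Big)\zeta\le\frac C{K^2}\int_{|x|\le2K}p+C\e^{-\kappa K}.
\end{equation}
Letting $K\to\infty$, we get $\int_{-\infty}^0D\dd t<\infty$.

By \eqref{force}, $\int(W-\frac m2)\nu=\int\nu v$. With \eqref{limit}, this implies
\[
p\le CD\,(1+|x-X|)\,.
\]
So the first term on the right of \eqref{loc} is at most $C\min\{D,K^{-2}\}$. By dominated convergence, its time integral tends to $0$ as $K\to\infty$. Integrating \eqref{force} against $\nu$ up to $x$, we also get
\[
\Big|\nu-\frac q2\Big|=\Big|\int_{-\infty}^x\Big(W-\frac m2-v\Big)\nu\Big|\le C\sqrt D\,.
\]

Since $D$ is integrable, we can choose $t_K\in[-aK^2,-aK^2/2]$ with $K^2D(t_K)\to0$. At these times $\int p\,\zeta\to0$, and $\phi(X+\cdot)\to\Phi_m(x_m+\cdot)$ in $C^1_{\rm loc}$. The exponential bound in \eqref{limit} then gives $\int e\,\zeta\to E_*$. Integrating \eqref{loc} from $t_K$ to a fixed time $t$ and letting $K\to\infty$, we conclude that $E(t)\le E_*$.

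\emph{Step 4: proof of \eqref{near}.} Normalize at $t_0$ and fix a large $K$. Points with $|r-1|\le K/\Lambda$ have been dealt with. If $K/\Lambda\le|r-1|\le\delta$, let $\ell$ be a small fixed multiple of $|r-1|$. By \eqref{path}, \eqref{sign} and \eqref{tails}, Lemma~\ref{L2} applies in the cylinder of radius $2\ell$ at $(r,t_0)$, with an error $C\e^{-\kappa K}+o(1)$. A solution of $\tau W_t=LW$ is locally bounded by its mean square and by its initial values. Using Lemma~\ref{L3} at each time of the cylinder, we obtain
\[
|W(r,t_0)-m/2|\le C\big(\delta^\gamma+K^{-1/2}\big)+o(1)\,.
\]
As $K$ is arbitrary, \eqref{near} follows.
\end{proof}

\section{Proofs}\label{S5}

\subsection{Convergence to the self-similar shell}

\begin{proposition}\label{P2}
In both regimes, $W(\rho R(t),t)/V(\rho)\to m$ uniformly for bounded $\rho>0$. In regime (A) this holds uniformly for all $\rho>0$. Moreover, uniformly for $t\ge t'$,
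\begin{equation}\label{law}
R(t')^2-R(t)^2-b\,(t-t')=o\big(R(t')^2\big)\,.
\end{equation}
\end{proposition}

\begin{proof}
Take a sequence of times $t_j$, and lengths $\varrho_j$ equal to $R(t_j)$. In regime (A) we also allow $\varrho_j/R(t_j)\to\infty$. Shift $t_j$ to $0$ and dilate by $\varrho_j$. Along a subsequence, the initial time tends to some $t_-\in[-\infty,0]$. In regime (B), $t_-=-\infty$.

Assume that $t_-<0$. By \eqref{B3} and \eqref{path}, we may suppose that the radii converge locally uniformly to a continuous function $R$. This function is positive for $t<0$, and tends to $\infty$ as $t\to-\infty$ if $t_-=-\infty$. By \eqref{tails}, $\phi\to m\,H(r-R(t))$ away from the curve.

Lemma~\ref{L2} then gives locally uniform convergence of $W$ away from the curve, up to the initial and final times. It also gives uniform convergence of $W/r^d$ near $r=0$, as long as $R>0$. By \eqref{near}, the convergence of $W$ is locally uniform across the curve too, and the limit equals $m/2$ on it. So the limit solves \eqref{stefan}. It satisfies the remaining hypotheses of Proposition~\ref{P1}, by \eqref{B1} and admissibility. Hence $W=m\,V(r/R(t))$ and $R(t)^2=R(0)^2-bt$.

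If $t_-=0$, no time elapses in the limit. The same estimates then show that $W$ converges to the limit of the initial data, which has the same form.

With $\varrho_j=R(t_j)$, we get the first statement, and \eqref{law} for $t-t'\le\theta R(t)^2$. The general case of \eqref{law} follows by adding steps along which $R$ decreases geometrically. Finally, if $\rho_j\to\infty$ in regime (A), we take $\varrho_j=\rho_jR(t_j)$ and evaluate the limit at $(r,t)=(1,0)$. There it equals $1/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{T2}}

Suppose that there are admissible data with $\mu\to\infty$ whose solutions are not trapped on all of $[0,T)$. The conditions \eqref{B1}--\eqref{B3} are closed and hold at $t=0$. So each of these solutions has a maximal trapped interval $[0,t_*]$, with $t_*<T$. We are in regime (A).

By Proposition~\ref{P2}, for large $\mu$, conditions \eqref{B1} and \eqref{B3} hold on $[0,t_*]$ with $1/200$ in place of $1/100$. Next, $\Phi(-4)<1/8$ and $\Phi(4)>7/8$. Lemma~\ref{L4} and Lemma~\ref{L1}(i)--(ii) therefore give
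\[
\phi\le W/3\ \text{ for }r\le R-4/\lambda\,,\qquad\phi\ge7/8\ \text{ for }r\ge R+4/\lambda\,.
\]
By continuity the solution remains trapped beyond $t_*$, a contradiction.

For a solution trapped on $[0,T)$, \eqref{B3} gives $bT\le\frac{101}{100}R(0)^2$. If $R$ did not tend to $0$, it would be bounded below, again by \eqref{B3}. Then $\nabla c$ would be bounded by \eqref{sign} and $|S|\le1$. The density $n$ would be bounded by \eqref{grad} for $r\ge R/2$, and by the bounds on $w$ and $w_r$ in the proof of Lemma~\ref{L2} for $r\le R/2$. This contradicts the maximality of $T$. \qed

\subsection{Proof of Theorems~\ref{T3} and \ref{T1}}

By Theorem~\ref{T2} we are in regime (B), and \eqref{mass} gives the statement on $m$. Letting $t\to T$ in \eqref{law}, we get $R(t')^2\sim b\,(T-t')$. The convergence of $W$ is part of Proposition~\ref{P2}.

It remains to treat
\[
\lambda^{-2}n=(R/r)^{d-1}\,\nu/\lambda\,.
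\]
For $|r-R|\le K/\lambda$, the convergence follows from Lemma~\ref{L4}. In the rest of $[R/2,NR]$, \eqref{tails} gives $\lambda^{-2}n\le C\e^{-\kappa K}+o(1)$. For $r\ge NR$, \eqref{grad} gives $\lambda^{-2}n\le CN^{-2(d-1)}+o(1)$. For $r\le R/2$, the quantity is exponentially small in $\Lambda$, by the bounds on $w$ and $w_r$. As $K$ and $N$ are arbitrary, Theorem~\ref{T3} is proved.

To obtain Theorem~\ref{T1}, take $\mu$ so large that $m\ge1-\delta$, and put $M_*=m\mu\,\Sph$. Then $\sigma=m\lambda$. Replacing $R$ by $R-x_m/\lambda$ changes neither $R$ nor $\lambda$ to leading order, and turns Theorem~\ref{T3} into the stated formula for $n$.

Since $|c_r|\le\mu r^{1-d}$, the solution is regular up to $T$ away from the origin. So $\phi(r,T)$ exists for every $r>0$, and it is at least $\lim\phi(2R(t),t)=m$. This gives the weak limit and its atom.

Finally, the change of $(n,c)$ into $\big(\varrho^2n(\varrho x,\varrho^2t),\,c(\varrho x,\varrho^2t)\big)$ preserves \eqref{KS} and multiplies the mass by $\varrho^{2-d}$. Any mass $M$ can thus be prescribed. \qed

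\section{Conclusions}\label{S6}

In dimensions $d\ge3$, the parabolic-parabolic model undergoes chemotactic collapse for every $\tau>0$, and it does so in a way which is stable under radial perturbations. The parabolic-elliptic approximation describes the cross-section of the shell correctly, but not its motion. Heuristically, that approximation is valid as long as $\tau\Lambda\ll1$. Since $\Lambda\to\infty$ during the collapse, it eventually fails for any fixed $\tau$. In the plane $\Lambda$ is constant, the losses of mass in Lemma~\ref{L1} are no longer summable, and the argument breaks down.

Several questions remain. We have not treated nonradial perturbations, bounded domains or a degradation term. We have not shown that the final atom has mass exactly $M_*$, because cells which trail the shell could in principle reach the origin at the same instant. Finally, it would be interesting to describe, for small $\tau$, the transition from the law $R\approx(T-t)^{1/d}$ of \cite{CGMN} to the law found here.

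\begin{thebibliography}{99}
\small
\bibitem{B98} P. Biler, Local and global solvability of some parabolic systems modelling chemotaxis, \emph{Adv. Math. Sci. Appl.} 8 (1998).
\bibitem{BCD} P. Biler, L. Corrias, J. Dolbeault, Large mass self-similar solutions of the parabolic-parabolic Keller--Segel model of chemotaxis, \emph{J. Math. Biol.} 63 (2011); arXiv:0908.4493.
\bibitem{BCKSV} M.P. Brenner, P. Constantin, L.P. Kadanoff, A. Schenkel, S.C. Venkataramani, Diffusion, attraction and collapse, \emph{Nonlinearity} 12 (1999).
\bibitem{CS} L.D. Chabi, Ph. Souplet, Sharp macroscopic blow-up behavior for the parabolic-elliptic Keller--Segel system in dimensions $n\ge3$, arXiv:2601.14469.
\bibitem{CGMN} C. Collot, T.-E. Ghoul, N. Masmoudi, V.T. Nguyen, Collapsing-ring blowup solutions for the Keller--Segel system in three dimensions and higher, \emph{J. Funct. Anal.} 285 (2023).
\bibitem{GK} Y. Giga, R.V. Kohn, Asymptotically self-similar blow-up of semilinear heat equations, \emph{Comm. Pure Appl. Math.} 38 (1985).
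\bibitem{GS} I. Glogi\'c, B. Sch\"orkhuber, Stable singularity formation for the Keller--Segel system in three dimensions, \emph{Arch. Ration. Mech. Anal.} 248 (2024).
\bibitem{HMV} M.A. Herrero, E. Medina, J.J.L. Vel\'azquez, Finite-time aggregation into a single point in a reaction-diffusion system, \emph{Nonlinearity} 10 (1997).
\bibitem{HV} M.A. Herrero, J.J.L. Vel\'azquez, A blow-up mechanism for a chemotaxis model, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 24 (1997).
\bibitem{LSU} O.A. Lady\v zenskaja, V.A. Solonnikov, N.N. Ural'ceva, \emph{Linear and Quasilinear Equations of Parabolic Type}, Amer. Math. Soc., 1968.
\bibitem{LZ} K. Lin, W. Zhang, Finite-time blow-up criterion for the fully parabolic Keller--Segel system in higher dimension, arXiv:2612.01090.
\bibitem{Sch} R. Schweyer, Stable blow-up dynamic for the parabolic-parabolic Patlak--Keller--Segel model, arXiv:1403.4975.
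\bibitem{St} M. Struwe, On the evolution of harmonic maps in higher dimensions, \emph{J. Differential Geom.} 28 (1988).
\bibitem{W13} M. Winkler, Finite-time blow-up in the higher-dimensional parabolic-parabolic Keller--Segel system, \emph{J. Math. Pures Appl.} 100 (2013).
\bibitem{W20a} M. Winkler, Blow-up profiles and life beyond blow-up in the fully parabolic Keller--Segel system, \emph{J. Anal. Math.} 141 (2020).
\bibitem{W20b} M. Winkler, Single-point blow-up in the Cauchy problem for the higher-dimensional Keller--Segel system, \emph{Nonlinearity} 33 (2020).
\end{thebibliography}

\end{document}
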